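# Orientation for derived equivalences of hyperkähler varieties and for stability conditions on K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huybrechts, Macrì and Stellari proved that derived equivalences of K3 surfaces preserve the orientation of the positive directions of the Mukai lattice. We prove this for projective hyperkähler varieties of every dimension and deformation type. This settles a problem raised by Taelman and determines the derived monodromy group in type K3^[2]. For K3 surfaces we prove more: the whole space of stability conditions, and not only its distinguished component, is a Galois covering of Bridgeland's period domain.

## 1. Introduction

Varieties are smooth and projective over $\mathbb C$. Equivalences are exact and $\mathbb C$-linear.

Let $X$ be a hyperkähler variety of dimension $2n$, so a K3 surface if $n=1$. Its extended Mukai space is
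$$\widetilde H(X)=\mathbb R\alpha\oplus H^2(X,\mathbb R)\oplus\mathbb R\beta .$$
It carries the orthogonal sum of the Beauville–Bogomolov form and the hyperbolic form $\alpha^2=\beta^2=0$, $(\alpha,\beta)=-1$. The signature is $(4,b_2-2)$, and $\alpha,\beta$ have type $(1,1)$. Put
$$\varepsilon(\lambda)=\alpha+\lambda+\tfrac12(\lambda,\lambda)\beta\qquad(\lambda\in H^2(X,\mathbb C)).$$
For a symplectic form $\sigma$ and a Kähler class $\omega$, the vectors $\operatorname{Re}\sigma,\operatorname{Im}\sigma,\operatorname{Re}\varepsilon(i\omega),\operatorname{Im}\varepsilon(i\omega)$ define the *natural orientation* of the positive directions.

By Taelman [Ta], an equivalence $\Phi:D^b(X)\to D^b(Y)$ of hyperkähler varieties induces a Hodge isometry $g_\Phi:\widetilde H(X)\to\widetilde H(Y)$, determined up to sign (see §4.1). The sign does not affect orientation. For K3 surfaces, $g_\Phi$ is $\pm$ the usual cohomological transform $\Phi^H$.

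### Previous results

Huybrechts, Macrì and Stellari [HMS] proved Szendrői's conjecture that $g_\Phi$ preserves orientation when $n=1$. Reinecke [R] extended this to twisted K3 surfaces, and Bragg [Bra] completed the extension to all characteristics.

In higher dimension the best results I know leave the orientation undecided. Write $O^+$ for orientation preserving isometries. For type K3^[2], Taelman [Ta, Theorem E] found a lattice $\Lambda\subset\widetilde H(X)$ such that the derived monodromy group satisfies
$$O^+(\Lambda)\subset \operatorname{DMon}(X)\subset O(\Lambda).$$
He remarked that it is "far from clear" whether the strategy of [HMS] can remove this ambiguity of index two. For type K3^[n], Beckmann [Be] proved $\widehat O^+(\Lambda)\subset\operatorname{DMon}(X)\subset O(\Lambda)$. The hat means acting by $\pm1$ on the discriminant group.

For a K3 surface $X$, let $N$ be the algebraic Mukai lattice. Let $\operatorname{Stab}(X)$ be the space of all numerical stability conditions with the support property with respect to $N$. Writing central charges as $Z=(\Omega,-)$ gives a local homeomorphism $\pi:\operatorname{Stab}(X)\to N_{\mathbb C}$. We use the following notation:

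- $\mathcal P\subset N_{\mathbb C}$ consists of the vectors whose real and imaginary parts span a positive plane.
- $\mathcal P^+$ is the one of its two components that contains $e^{i\omega}$ for $\omega$ ample.
- $\mathcal P_0$ and $\mathcal P_0^+$ are obtained by removing all $\delta^\perp$ with $\delta\in N$, $\delta^2=-2$.
- $\operatorname{Aut}^0$ is the group of cohomologically trivial autoequivalences.

Bridgeland [Br2, Theorem 1.1] proved that one component, $\operatorname{Stab}^\dagger(X)$, is a Galois covering of $\mathcal P_0^+$. Its group is the stabilizer of that component in $\operatorname{Aut}^0$. The theorem of [HMS] says precisely that the translates of $\operatorname{Stab}^\dagger(X)$ by autoequivalences also lie over $\mathcal P_0^+$. It says nothing about other components.

### New results

**Theorem A.** *For every equivalence $\Phi:D^b(X)\to D^b(Y)$ of projective hyperkähler varieties, $g_\Phi$ preserves the natural orientation.*

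**Corollary 1.** *If $X$ is of type K3^[n], where $n=2$ or $n-1$ is a prime power, then $\operatorname{DMon}(X)=O^+(\Lambda)$. If $X=S^{[2]}$ for a K3 surface $S$, and $\operatorname{NS}(X)$ contains a hyperbolic plane, then the image of $\operatorname{Aut}D^b(X)$ on cohomology is exactly the group of orientation preserving Hodge isometries of $\Lambda$.*

*Proof.* The group $\operatorname{DMon}(X)$ is generated by composites of parallel transports and cohomological transforms of equivalences. Parallel transport preserves the natural orientation, so Theorem A gives $\operatorname{DMon}(X)\subset O^+(\Lambda)$. For the stated $n$, the discriminant form has no isometries other than $\pm1$, so the lower bounds above give equality. In the second case, [Ta, Theorem F] places the image between the orientation preserving Hodge isometries and all Hodge isometries of $\Lambda$. ∎

**Theorem B.** *Let $X$ be a projective K3 surface.*

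1. *Every $\tau\in\operatorname{Stab}(X)$ satisfies $\pi(\tau)\in\mathcal P_0^+$.*
2. *The map $\pi:\operatorname{Stab}(X)\to\mathcal P_0^+$ is a covering, and $\operatorname{Aut}^0$ acts simply transitively on its fibres. In particular, every component is a translate of $\operatorname{Stab}^\dagger(X)$.*

In Picard rank one, $\operatorname{Stab}^\dagger(X)$ is contractible and preserved by all autoequivalences [BB]. Hence:

**Corollary 2.** *For a projective K3 surface of Picard rank one, the whole space $\operatorname{Stab}(X)$ is connected and contractible.*

We do not treat twisted hyperkähler varieties, and we do not prove connectedness in higher Picard rank.

### Method

From [HMS] we take the idea of deforming a kernel and returning to the special fibre with a sheaf. We deform in a very general *noncommutative* direction. Every kernel that survives then acts on the Verbitsky component as a multiple of $\Phi^H$. So any nonzero surviving sheaf suffices, and we need not classify the equivalences of a general fibre. Such a sheaf is produced by an abstract form of Langton's elementary modifications [Lt].

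## 2. Langton classes

**Definition.** A *Langton class* in a triangulated category $\mathcal T$ is a class $\mathcal L$ of objects, closed under isomorphisms and shifts, with the following property. For every exact triangle $F\to E\to G\to F[1]$ with $E\in\mathcal L$, at least one of these holds:

- **(a)** $F,G\in\mathcal L$.
- **(b)** There is an exact triangle $G\to E'\to F\xrightarrow{w}G[1]$ with $E'\in\mathcal L$ and $w\ne0$.

In case (b), $[E']=[E]$ in $K_0(\mathcal T)$.

**Lemma 2.1.** *Let $\mathcal A$ be the noetherian heart of a bounded t-structure, and let $v$ be a homomorphism from $K_0(\mathcal T)$ to an abelian group. If $\mathcal L$ contains an object with $v\neq0$, then so does $\mathcal L\cap\mathcal A$.*

*Proof.* Let $E\in\mathcal L$ have $v(E)\ne0$ and cohomology in degrees $[a,b]$. We induct on $b-a$, the case $a=b$ being clear. Apply the definition to
$$\tau_{<b}E\to E\to H^b(E)[-b].$$
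In case (a), one of the outer terms has $v\neq0$, and induction applies.

In case (b), $w$ corresponds to a nonzero map $H^{b-1}(E)\to H^b(E)$, whose cokernel is $H^b(E')$. Thus $E'$ has cohomology in $[a,b]$, and $H^b(E')$ is a proper quotient of $H^b(E)$. Replace $E$ by $E'$ and repeat. Since $\mathcal A$ is noetherian, case (a) eventually occurs. ∎

**Lemma 2.2.** *Let $W$ be a variety, and let $\mu$ be the slope defined by ample $\mathbb Q$-divisors $L_1,\dots,L_{\dim W-1}$. Let $\mathcal L\subset D^b(W)$ be a Langton class containing a nonzero sheaf. Suppose all nonzero sheaves in $\mathcal L$ have positive rank and the same slope. Then $\mathcal L$ contains a nonzero torsion-free $\mu$-semistable sheaf.*

*Proof.* Suppose not, and start with a nonzero sheaf $E_0\in\mathcal L$. Given $E_k$, let $F_k$ be its torsion subsheaf if this is nonzero, and its maximal destabilizing subsheaf otherwise. Then $Q_k=E_k/F_k$ is torsion-free and $F_k\notin\mathcal L$. Case (b) gives a nonsplit sequence
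$$0\to Q_k\to E_{k+1}\to F_k\to0,\qquad E_{k+1}\in\mathcal L .$$
We claim that for $k\gg0$ the map $F_{k+1}\to F_k$ is injective, with cokernel of codimension at least two.

If all $E_k$ have torsion, these maps are injective because $Q_k$ is torsion-free. The divisorial multiplicities of $F_k$ stabilize, which gives the claim.

Otherwise $E_k$ is torsion-free for all large $k$. As $\mu_{\max}(Q_k)<\mu(F_k)$, we have $\mu(F_{k+1})\le\mu(F_k)$, with equality only if $F_{k+1}\cap Q_k=0$. These slopes lie in a discrete set and exceed $\mu(E_0)$, so they stabilize. Then the ranks stabilize too, and the claim follows from ampleness of the $L_i$.

For large $k$ we therefore have exact sequences
$$0\to Q_k\to Q_{k+1}\to F_k/F_{k+1}\to0.$$
The last term is nonzero because the extension defining $E_{k+1}$ does not split. So the $Q_k$ form a strictly increasing chain in their common reflexive hull, which is impossible. ∎

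For a stability condition $\tau=(Z,\mathscr P)$, the mass $\mathsf m(E)$ is the sum of $|Z|$ over the Harder–Narasimhan (HN) factors of $E$. It is subadditive in exact triangles [Ik, Proposition 3.3]. The support property says that $\|v(E)\|\le C|Z(E)|$ for all semistable $E$, with $C$ fixed.

**Lemma 2.3.** *Let $X$ be a K3 surface and $\tau\in\operatorname{Stab}(X)$. A Langton class in $D^b(X)$ containing an object $E$ with $v(E)\ne0$ contains a nonzero $\tau$-semistable object.*

*Proof.* Take the triangle $F\to E\to G$ in which $F$ is the first HN factor, of phase $\phi$. In case (a) we are done.

In case (b), $E'\neq0$ has HN phases in $[\phi^-(E),\phi]$, and
$$\mathsf m(E')\le\mathsf m(F)+\mathsf m(G)=\mathsf m(E).$$
Suppose the first HN factor $F'$ of $E'$ still has phase $\phi$. Since $\operatorname{Hom}(\mathscr P(\phi),G)=0$, the composite $F'\to E'\to F$ is injective in the abelian category $\mathscr P(\phi)$. It is not an isomorphism, because $w\ne0$. Hence $|Z(F')|<|Z(F)|$.

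Replacing $E$ by $E'$ thus strictly decreases $(\phi,|Z(F)|)$ in lexicographic order. Phases and masses stay bounded, so the support property allows only finitely many such pairs. The process terminates. ∎

## 3. Langton classes from deformations

### 3.1. Liftable objects

Let $X$ be a variety, and choose a dg algebra $A$ with $\operatorname{Perf}(A)\simeq D^b(X)$. Perfect $A$-bimodules then correspond to objects of $D^b(X\times X)$. Tensor product corresponds to the composition $\circ$ of kernels, and $A$ corresponds to $\mathcal O_\Delta$ [To, §8].

A class $\xi\in HH^2(X)=\operatorname{Hom}(\mathcal O_\Delta,\mathcal O_\Delta[2])$ gives a class $\xi_E\in\operatorname{Ext}^2(E,E)$ for $E\in D^b(X)$. For a kernel $K$ it gives two classes $\xi\circ K,\ K\circ\xi\in\operatorname{Ext}^2(K,K)$.

Let $B=\bigoplus_{p\ge0}A[1]^{\otimes p}$ be the bar coalgebra, with codifferential $b_0$. Its coderivations form the shifted Hochschild complex of $A$. A *formal deformation* is a series
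$$b=b_0+tb_1+t^2b_2+\cdots$$
of degree one coderivations with $b^2=0$. Curvature terms are allowed. Its *direction* is $\xi=[b_1]\in HH^2(X)$.

We treat modules and bimodules together. For a graded vector space $M$, let $\overline M$ be the cofree comodule $M\otimes B$, respectively the cofree bicomodule $B\otimes M\otimes B$. An $A_\infty$-(bi)module structure on $M$ is a degree one coderivation $D_0$ of $\overline M$ over $b_0$ with $D_0^2=0$. Morphism complexes consist of (bi)comodule maps. The category $\mathcal T=D^b(X)$, respectively $D^b(X\times X)$, is equivalent to a strictly full triangulated subcategory of the resulting homotopy category [LH]. We use the usual Koszul signs.

A *prelift* of $(M,D_0)$ is a series $D=\sum t^kD_k$, where $D_k$ is a degree one coderivation over $b_k$. Prelifts exist: for $k\geq1$ take $D_k=1\otimes b_k$, respectively $b_k\otimes1\otimes1+1\otimes1\otimes b_k$. Both $D^2$ and the difference of two prelifts are series of (bi)comodule maps.

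A *lift* is a prelift with $D^2=0$. Let $\mathcal L_b$ be the class of objects of $\mathcal T$ having some representative that admits a lift. The diagonal bimodule lies in $\mathcal L_b$: use the operations of $b$ itself.

**Proposition 3.1.** *$\mathcal L_b$ is a Langton class.*

*Proof.* It is clearly closed under isomorphisms and shifts. Let $F\to E\to G$ be a triangle. Let $M$ be a representative of $E$ with a lift, and let $Q$ represent $G$, with a prelift $D_Q$. Let $p:\overline M\to\overline Q$ represent $E\to G$. On $Q[-1]\oplus Q$, the operator
$$\begin{pmatrix}-D_Q&1\\-D_Q^2&D_Q\end{pmatrix}$$
squares to zero, and its reduction modulo $t$ is contractible. Add this summand to $M$, and conjugate by the automorphism $(x,y,z)\mapsto(x,y,z+px)$ of $\overline M\oplus\overline Q[-1]\oplus\overline Q$. We obtain a lift of $E$ of the form
$$D=\begin{pmatrix}D_F&u\\ w&D_G\end{pmatrix},\qquad w\equiv0\pmod t .$$
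Here $D_F$ and $D_G$ are prelifts of representatives of $F$ and $G$, on $M\oplus Q[-1]$ and $Q$. The entries $u,w$ are series of (bi)comodule maps.

If $w=0$, then $D_F^2=D_G^2=0$, and (a) holds. Otherwise let $t^kw_k$ be the leading term of $w$. The equation $wD_F+D_Gw=0$ shows that $w_k$ is closed. So it defines a class $[w_k]\in\operatorname{Hom}(F,G[1])$.

If $[w_k]\ne0$, conjugate by $\operatorname{diag}(1,t^{-k})$. The result
$$\begin{pmatrix}D_F&t^ku\\ t^{-k}w&D_G\end{pmatrix}$$
has no poles and squares to zero. Its reduction is an extension of $F$ by $G$ with class $[w_k]$, so (b) holds.

If $[w_k]=0$, write $w_k=D_{G,0}h-hD_{F,0}$, and conjugate by $\left(\begin{smallmatrix}1&0\\t^kh&1\end{smallmatrix}\right)$. This does not change $D$ modulo $t^k$, and it makes $w$ divisible by $t^{k+1}$. Repeat. If (b) never occurs, the conjugations converge $t$-adically to a lift with $w=0$, and (a) holds. ∎

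We also need the standard obstruction calculation (cf. [Lo]). Suppose $b^2\equiv0\pmod{t^{k+1}}$ and $D^2\equiv0\pmod{t^k}$. The coefficient $o_k$ of $t^k$ in $D^2$ is a closed map of degree two. Its class vanishes exactly when $D_k$ can be changed to make $o_k=0$.

For a module $E$ and a Hochschild $2$-cocycle $\eta$, the commutator $[D_0,1\otimes\eta]$ is the bar representative of $\pm\eta_E$. On a dg module it is $(x,a_1,\dots,a_p)\mapsto\pm x\,\eta(a_1,\dots,a_p)$. For a bimodule $K$ there are two such terms, and they represent the two actions of $\eta$ with opposite signs. Consequently
$$[o_1]=\pm\xi_E,\qquad\text{respectively}\qquad[o_1]=\pm(\xi\circ K-K\circ\xi).\tag{1}$$
In the module case, adding $\eta$ to $b_k$ changes $[o_k]$ by $\pm\eta_E$.

### 3.2. Kernels on hyperkähler varieties

Let $X$ be hyperkähler. We use three known results.

**(F1)** Every class in $HH^2(X)$ is the direction of a formal deformation. Indeed, the Hochschild dg Lie algebra of a smooth proper Calabi–Yau dg algebra is quasi-isomorphic to an abelian one [Iw, Theorem 1.3]; see also [Tu]. For K3 surfaces and type K3^[n], (F1) is immediate from $HH^3(X)=0$.

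**(F2)** The Todd-twisted Hochschild–Kostant–Rosenberg isomorphism $HH_*(X)\simeq H^*(X,\mathbb C)$ identifies the action of any kernel $K$ with $\Phi_K^H$ [MS, Theorem 1.2].

**(F3)** Let $\mathfrak g(X)$ be the Looijenga–Lunts–Verbitsky algebra. Under (F2), $\mathfrak g(X)_{\mathbb C}$ is generated by the $\mathfrak{sl}_2$-triples of those elements of $HH^2(X)$ that satisfy hard Lefschetz for the Hochschild grading [Ta, §2.4]. The Verbitsky component $SH(X)$, the subalgebra of cohomology generated by $H^2$, is an absolutely irreducible $\mathfrak g(X)$-module [Ta, §3].

**Proposition 3.2.** *There is a Langton class in $D^b(X\times X)$ which contains $\mathcal O_\Delta$ and all of whose objects act on $SH(X)$ by rational scalars.*

*Proof.* For each $\Theta\in\operatorname{End}H^*(X,\mathbb Q)$, the elements of $HH^2(X)$ whose action commutes with $\Theta$ form a linear subspace. There are only countably many $\Theta$. Choose $\xi$ outside all of these subspaces that are proper. By (F1), choose $b$ with direction $\xi$. We show that $\mathcal L_b$ works.

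Let $K\in\mathcal L_b$. Then $\xi\circ K=K\circ\xi$ by (1). Recall the action of $K$ on $HH_*(X)=\operatorname{Hom}^*(S^{-1},\mathcal O_\Delta)$, where $S$ is the Serre kernel [CW]. If $K^R$ is the right adjoint kernel, it sends $a$ to
$$S^{-1}\longrightarrow K\circ S^{-1}\circ K^R\xrightarrow{K\circ a\circ K^R}K\circ K^R\longrightarrow\mathcal O_\Delta .$$
Replacing $a$ by $\xi a$ inserts $K\circ\xi\circ K^R=\xi\circ K\circ K^R$ before the last arrow. By naturality this is the same as applying $\xi$ after that arrow.

So $\Phi_K^H$ commutes with $\xi$, by (F2). It is rational, so it commutes with all of $HH^2(X)$ by the choice of $\xi$. It also preserves the Hochschild grading. An endomorphism commuting with the elements $e,h$ of an $\mathfrak{sl}_2$-triple commutes with $f$. Hence $\Phi_K^H$ commutes with $\mathfrak g(X)$.

Finally, $\Phi_K^H$ acts by a scalar on the line $HH_{2n}(X)=\mathbb C\sigma^n$. This line generates $SH(X)_{\mathbb C}$, so $\Phi_K^H$ acts by that scalar on all of $SH(X)$. The scalar is rational because $\Phi_K^H$ is. ∎

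### 3.3. Objects on K3 surfaces

**Proposition 3.3.** *Let $X$ be a K3 surface, and let $v\in N$ be primitive with $v^2\ge-2$. There is a Langton class in $D^b(X)$ which contains an object of class $v$ and all of whose objects have class in $\mathbb Zv$.*

*Proof.* There is an object $E$ of class $v$ with $\operatorname{End}(E)=\mathbb C$, by the existence theorem for stable objects of Mukai, Kuleshov and Yoshioka; see [BM, §6]. By Serre duality the trace $\operatorname{Ext}^2(E,E)\to\mathbb C$ is an isomorphism.

Serre duality also identifies $HH^2(X)^*$ with $HH_0(X)$. For any object $F$, the functional $\xi\mapsto\operatorname{tr}(\xi_F)$ corresponds to the Chern character of $F$ [C, Theorem 4.5]. So there is an injective linear map $N_{\mathbb C}\to HH^2(X)^*$, $w\mapsto\ell_w$, with $\ell_{v(F)}(\xi)=\operatorname{tr}(\xi_F)$.

Choose $\xi\in\ker\ell_v$ with $\ell_w(\xi)\ne0$ for all $w\in N\setminus\mathbb Zv$. By (1), $E$ lifts to first order in the direction $\xi$.

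We now construct $b$ and a lift of $E$ together. At order $k\ge2$, the deformation $b$ extends because $HH^3(X)=0$. The map $\eta\mapsto\eta_E$ is onto $\operatorname{Ext}^2(E,E)$ because $\ell_v\ne0$. So we can alter $b_k$ by a cocycle to make $[o_k]=0$.

Thus $E\in\mathcal L_b$. Every $F\in\mathcal L_b$ has $\xi_F=0$, and hence $v(F)\in\mathbb Zv$. ∎

## 4. Proof of Theorem A

### 4.1. The isometry and a polynomial

We recall the following from [Ta, §3]. There is an isomorphism $\mathfrak g(X)_{\mathbb R}\simeq\mathfrak{so}(\widetilde H(X))$. Cup product with $\lambda\in H^2$ corresponds to the operator
$$e_\lambda:\quad\alpha\mapsto\lambda,\qquad\mu\mapsto(\lambda,\mu)\beta,\qquad\beta\mapsto0.$$
There is an equivariant embedding $\psi:SH(X)_{\mathbb R}\to\operatorname{Sym}^n\widetilde H(X)$ with $\psi(1)=\alpha^n$. Its image is the irreducible summand whose highest weight is $n$ times that of $\widetilde H(X)$. In particular $\psi(e^\lambda)=\varepsilon(\lambda)^n$. Integration over $X$ is a nonzero multiple of the coefficient of $\beta^n$.

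By [Ta, Theorems A and B], $\Phi^H$ identifies $\mathfrak g(X)$ with $\mathfrak g(Y)$ and $SH(X)$ with $SH(Y)$. Comparing highest weights gives an equivariant real isomorphism $g:\widetilde H(X)\to\widetilde H(Y)$, unique up to a scalar. It is a similitude by Schur's lemma. It respects Hodge types, because the Hochschild grading operator lies in $\mathfrak g_{\mathbb C}$ and is preserved by $\Phi^H$. Its multiplier is positive, because $(\sigma,\bar\sigma)>0$ on both sides. After rescaling we obtain the isometry $g=g_\Phi$.

By Schur's lemma, $\Phi^H|_{SH(X)}$ is a nonzero multiple of the restriction of $\operatorname{Sym}^ng$. The coefficient of $\beta$ in a vector $u$ is $-(u,\alpha)$. Hence, for a real constant $\kappa\ne0$,
$$\int_Y\Phi^H(e^\lambda)e^\mu=\kappa\,\bigl(\exp(e_\mu)\,g\varepsilon(\lambda),\alpha\bigr)^n=\kappa\,\bigl(g\varepsilon(\lambda),\varepsilon(-\mu)\bigr)^n.\tag{2}$$

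Fix ample classes $H$ on $X$ and $H'$ on $Y$, and set
$$f(x,y)=\bigl(g\varepsilon(xH),\varepsilon(-yH')\bigr)=\sum_{0\le j,k\le2}a_{jk}x^jy^k .$$

The map $g$ preserves the oriented planes $\langle\operatorname{Re}\sigma,\operatorname{Im}\sigma\rangle$. So we need only consider their orthogonal complements $\widetilde H^{1,1}$, which have two positive directions. For $R>0$, let $J(R)$ be the determinant of the pairing between the real and imaginary parts of $g\varepsilon(iRH)$ and those of $\varepsilon(iRH')$. Then $g$ preserves orientation if and only if $J(R)>0$ for one, equivalently every, $R>0$. Direct expansion gives
$$\begin{aligned}J(R)&=\tfrac14\bigl(|f(iR,iR)|^2-|f(iR,-iR)|^2\bigr)\\&=J_6R^6+\bigl(a_{11}(a_{20}+a_{02})-a_{10}a_{21}-a_{01}a_{12}\bigr)R^4+O(R^2),\end{aligned}\tag{3}$$
where $J_6=a_{12}a_{21}-a_{11}a_{22}$.

We claim that
$$g\beta\notin\mathbb R\beta\ \Longrightarrow\ J_6\neq0.\tag{4}$$
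Up to a nonzero factor, $J_6$ is the determinant of the pairing between $U=g\langle H,\beta\rangle$ and $U'=\langle H',\beta\rangle$. The plane $U$ is positive semidefinite with radical $\mathbb Rg\beta$. The orthogonal complement of $U'$ in $\widetilde H^{1,1}(Y)$ is negative semidefinite with radical $\mathbb R\beta$. Their intersection therefore lies in $\mathbb Rg\beta\cap\mathbb R\beta$. This proves (4).

### 4.2. Replacing the kernel by a sheaf

Let $P$ be the kernel of $\Phi$. Transport the class of Proposition 3.2 by the equivalence $K\mapsto P\circ K$. We obtain a Langton class $\mathcal L\subset D^b(X\times Y)$ containing $P$. For each $G\in\mathcal L$ there is $m(G)\in\mathbb Q$ with
$$\int v(G)\,(a\boxtimes a')=m(G)\int v(P)\,(a\boxtimes a')\qquad(a\in SH(X),\ a'\in H^*(Y)).\tag{5}$$
Here $v=\operatorname{ch}\cdot\sqrt{\operatorname{td}_{X\times Y}}$. Put
$$p_G(x,y)=\int_{X\times Y}v(G)\,e^{xH+yH'}.$$
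By (2) and (5), $p_G=m(G)\,\kappa f^n$.

Suppose $G$ is a nonzero sheaf of dimension $e$, and let $[G]$ be its effective $e$-dimensional support cycle. The top homogeneous part of $p_G$ is $[G]\cdot(xH+yH')^e/e!$. This is nonzero and has nonnegative coefficients. In particular, **every nonzero sheaf $G\in\mathcal L$ has $m(G)\neq0$.**

By Lemma 2.1 such a sheaf exists. Let $f_{\rm top}$ be the top homogeneous part of $f$. We conclude that
$$\text{all nonzero coefficients of }f_{\rm top}^{\,n}\text{ have the same sign.}\tag{6}$$

### 4.3. The three cases

**Case 1: $g\beta\in\mathbb R\beta$.** Then $a_{22}=a_{21}=a_{12}=0$, while $a_{20},a_{02}\ne0$. The vectors $gH$ and $H'$ are positive in the space $(\beta^\perp\cap\widetilde H^{1,1}(Y))/\mathbb R\beta$, which has only one positive direction. So $a_{11}\neq0$, and
$$f_{\rm top}=a_{20}x^2+a_{11}xy+a_{02}y^2 .$$
Comparing the coefficients of $x^{2n}$ and $x^{2n-1}y$ in (6) gives $a_{20}a_{11}>0$. Similarly $a_{02}a_{11}>0$. By (3), $J(R)>0$ for large $R$.

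**Case 2: $g\beta\notin\mathbb R\beta$ and $a_{22}=0$.** By (4), $J_6=a_{12}a_{21}\ne0$. So $f_{\rm top}=xy(a_{21}x+a_{12}y)$, and (6) gives $J_6>0$.

**Case 3: $a_{22}\ne0$.** Then $g\beta\notin\mathbb R\beta$. Put $d=2n$ and $r=\operatorname{rk}P$. Write $c_1(P)=c+c'$ with $c\in H^2(X)$ and $c'\in H^2(Y)$. The coefficients $p_{jk}$ of $p_P$ satisfy
$$p_{dd}=\frac{r\,(H^d)(H'^d)}{d!^2},\qquad p_{d-1,d-1}=\frac{\operatorname{ch}_2(P)H^{d-1}H'^{d-1}}{(d-1)!^2},$$
$$p_{d-1,d}=\frac{(cH^{d-1})(H'^d)}{d!\,(d-1)!},\qquad p_{d,d-1}=\frac{(H^d)(c'H'^{d-1})}{d!\,(d-1)!}.$$
There is no Todd correction, since classes pulled back from $H^4(X)$ or $H^4(Y)$ have zero product with $H^{d-1}H'^{d-1}$.

Let $\Delta=c_1^2-2\operatorname{rk}\cdot\operatorname{ch}_2$ be the discriminant. Compute $p_{d-1,d}\,p_{d,d-1}-p_{dd}\,p_{d-1,d-1}$ once from these formulas and once from $p_P=\kappa f^n$. This gives
$$\frac{(H^d)(H'^d)}{2\,d!^2(d-1)!^2}\;\Delta(P)H^{d-1}H'^{d-1}=n\kappa^2a_{22}^{2n-2}J_6 .\tag{7}$$

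Since $p_{dd}=\kappa a_{22}^n$, we have $r\ne0$. Both $H^{4n}(X)$ and $H^{4n-2}(X)$ lie in $SH(X)$ by hard Lefschetz. So (5) gives
$$\operatorname{rk}G=m(G)\,r,\qquad c_1(G)=m(G)\,c_1(P)\qquad(G\in\mathcal L).$$
Thus Lemma 2.2 applies to $\mathcal L$ for any ample divisors. Equation (5) also gives $\Delta(G)\gamma=m(G)^2\Delta(P)\gamma$ for every homogeneous polynomial $\gamma$ of degree $2d-2$ in $H,H'$.

For rational $s>0$, let
$$\gamma_s=(H+sH')^{d-1}(sH+H')^{d-1}.$$
By Lemma 2.2, $\mathcal L$ contains a nonzero torsion-free sheaf $G_s$ that is slope semistable with respect to $(H+H')\gamma_s$. Bogomolov's inequality for a collection of ample divisors [La, Theorem 3.2] says that $\Delta(G_s)\gamma_s\ge0$. Hence $\Delta(P)\gamma_s\ge0$.

Letting $s\to0$ and using (7), we get $J_6\ge0$. By (4), $J_6>0$.

In every case $J(R)>0$ for large $R$. This proves Theorem A. ∎

## 5. Proof of Theorem B

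Let $X$ be a K3 surface, and put $v_0=(0,0,1)$.

### 5.1. Central charges lie in $\mathcal P_0$

Let $\tau\in\operatorname{Stab}(X)$. Proposition 3.3 and Lemma 2.3 give:

> $(*)$ For each primitive $v\in N$ with $v^2\ge-2$, some positive multiple of $v$ is the class of a $\tau$-semistable object.

The support property now yields $\|v\|\le C|Z(v)|$ for all $v\in N$ with $v^2\ge-2$. By homogeneity and density, this also holds for all real $v$ with $v^2\ge0$. So $\ker Z\subset N_{\mathbb R}$ is negative definite and contains no $(-2)$-class.

Since $N$ has signature $(2,\rho)$ and $\ker Z$ has codimension at most two, its orthogonal complement is a positive plane. Hence $\pi(\tau)\in\mathcal P_0$.

### 5.2. Central charges lie in $\mathcal P^+$

Fix a very ample line bundle $L$, with class $H$. Every $\Omega\in\mathcal P$ has $(\Omega,v_0)\ne0$. So it is a complex multiple of a unique vector $(1,\theta+i\omega,z)$, and then $\omega^2>0$. The sign of $\omega H$ is locally constant on $\mathcal P$. It is positive on $\mathcal P^+$ and negative on the other component.

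Suppose some $\tau$ lies over the other component. Since $\pi$ is open, we can perturb and rescale so that $\pi(\tau)=(1,\theta+i\omega,z)$ is defined over $\mathbb Q(i)$, with $\omega H<0$.

The heart $\mathcal A=\mathscr P((0,1])$ is then noetherian [AP, Proposition 5.0.1]. By [AP, Theorem 2.6.1] and [P, Theorem 3.3.6],
$$\{K\in D^b(X\times X):\ \Phi_K(L^k)\in\mathcal A\text{ for all }k\gg0\}$$
is the noetherian heart of a bounded t-structure. By Proposition 3.2 and Lemma 2.1, it contains a kernel $K$ with $\Phi_K^H=m\cdot\mathrm{id}$ and $m\ne0$.

Put $M_k=\Phi_K(L^k)$. Then
$$\operatorname{Re}Z(M_k)=-\tfrac12mH^2k^2+O(k),\qquad\operatorname{Im}Z(M_k)=m(\omega H)k+O(1).$$
Since $M_k\in\mathcal A$ for large $k$, we must have $m<0$. Therefore $\arg Z(M_k)\to0$.

On the other hand, choose a base point free subspace $V\subset H^0(L)$ of dimension three. Apply $\Phi_K$ to the exact Koszul complex
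$$0\to L^{k-2}\to\Lambda^2V\otimes L^{k-1}\to V\otimes L^k\to L^{k+1}\to0 .$$
For all $k$ at least some $k_0$, the four resulting objects lie in $\mathcal A$. The cone of $V\otimes M_k\to M_{k+1}$ then has $\mathcal A$-cohomology only in negative degrees, so this map is surjective.

Thus each $M_k$ with $k\geq k_0$ is a quotient of a direct sum of copies of $M_{k_0}$. All its HN phases are therefore at least $\phi^-(M_{k_0})>0$. This contradicts $\arg Z(M_k)\to0$ and proves part 1.

By [Br2, Proposition 8.3], $\pi^{-1}(\mathcal P_0)\to\mathcal P_0$ is a covering. Hence every component of $\operatorname{Stab}(X)$ is a covering of the connected space $\mathcal P_0^+$.

### 5.3. A bound on morphisms by mass

To identify the components we need moduli spaces. The following bound was conjectured for all smooth proper categories in [HR]. It is known on distinguished components [L+]. The use of a spherical object of very small mass is inspired by the Brill–Noether arguments of Bayer and Feyzbakhsh.

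**Lemma 5.1.** *For every $\tau\in\operatorname{Stab}(X)$ and $F\in D^b(X)$, there is a constant $C_F$ such that $\sum_i\dim\operatorname{Ext}^i(F,E)\le C_F\,\mathsf m(E)$ for all $E$.*

*Proof.* The objects $F$ with this property form a thick subcategory. It depends only on the component of $\tau$, since masses for two points of a component are comparable [Br1, Proposition 8.1]. Line bundles generate $D^b(X)$, and their stable factors are spherical by Mukai's lemma [HMS2, §2]. So we may assume that $F=S$ is stable and spherical. Put $\delta=v(S)$.

Stability of $S$ is an open condition. After a very general small perturbation and a rotation, we may assume that $S$ has phase $1$ and
$$N\cap\ker\operatorname{Im}Z=\mathbb Z\delta .\tag{8}$$
Let $\Omega=\pi(\tau)$, and for $0\le s\le1$ set
$$\Omega_s=\Omega+\tfrac12(1-s)Z(\delta)\,\delta .$$
Then $Z_s(\delta)=sZ(\delta)$ and $\operatorname{Im}Z_s=\operatorname{Im}Z$. Decreasing $s$ shrinks the component of $\Omega$ along the negative vector $\delta$, so all $\Omega_s$ lie in $\mathcal P^+$. By (8), they lie in $\mathcal P_0^+$ for $s>0$.

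Lift this path to $\tau_s$ for $0<s\le1$, with $\tau_1=\tau$. By (8), semistability and stability of $S$ coincide along the path. The first is a closed condition and the second is open, so $S$ remains stable of phase $1$. It is the only such object. Indeed, any other would have class $\delta$, and $\chi(\delta,\delta)=2$ would give a nonzero map between the two in one direction.

There is a constant $C$, independent of $s$, such that
$$\|w\|\le C|Z_s(w)|\qquad(w\in N,\ w^2\ge-2,\ w\ne\pm\delta).\tag{9}$$
To see this, note that compactness of $[0,1]$ gives $c_1,c_2>0$ with $c_1\|w\|^2\le c_2|Z_s(w)|^2-w^2$ for all $w$ and $s$. This proves (9) outside a finite set of $w$. The remaining nonzero $w$ have $\operatorname{Im}Z_s(w)=\operatorname{Im}Z(w)\ne0$.

Replace $\tau$ by $\tau_s$, with $s$ so small that $C|Z_s(\delta)|\le\|\delta\|/2$. It suffices to prove the bound for stable $E$ of phase in $(0,1)$. By stability and Serre duality, $\operatorname{Ext}^i(S,E)=0$ unless $i=1,2$. Put $h=\dim\operatorname{Ext}^1(S,E)$, and form the universal extension
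$$0\to E\to E'\to S^{\oplus h}\to0$$
in $\mathscr P((0,1])$. Then $\operatorname{Hom}(S,E')=0$. So all stable factors of $E'$ have phases in $(0,1)$, and their classes satisfy (9). Hence
$$\|v(E)+h\delta\|\le C\,\mathsf m(E')\le C|Z(E)|+\tfrac12h\|\delta\| .$$
Together with $\|v(E)\|\le C|Z(E)|$, this gives $h\|\delta\|\le4C|Z(E)|$. Finally, $\dim\operatorname{Ext}^2(S,E)=h-(\delta,v(E))$ is also bounded by a constant times $|Z(E)|$. ∎

Halpern-Leistner and Robotis prove the following [HR, Introduction and §2]. If a stability condition on a smooth proper category satisfies this bound, then its semistable objects of fixed class and phase form an open algebraic substack of the stack of objects, with a proper good moduli space. By Lemma 5.1 this applies to every $\tau\in\operatorname{Stab}(X)$.

### 5.4. Every component is a translate

Let $\Sigma$ be a component. Choose very general $\theta,\omega\in\operatorname{NS}(X)_{\mathbb R}$, with $\omega$ ample and $\omega^2>2$. Then $\Omega=e^{\theta+i\omega}$ lies in $\mathcal P_0^+$, and $N\cap\ker\operatorname{Im}Z=\mathbb Zv_0$. By §5.2 there is $\tau\in\Sigma$ over $\Omega$.

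By $(*)$, there is a semistable object of phase $1$ and class $mv_0$ for some $m\ge1$. Choose $m$ minimal. Then all such objects are stable. Let $M$ be a connected component of their moduli space. It is proper by §5.3.

We now apply Mukai's argument, in the form used in [BM, §7]. The space $M$ is smooth and symplectic of dimension two [In], and hence is a projective surface. Distinct points of $M$ represent objects with no $\operatorname{Ext}$'s between them, by stability, Serre duality and $v_0^2=0$. By the criterion of Bridgeland and Căldăraru, the twisted universal family gives an equivalence
$$\Psi:D^b(M,\gamma)\to D^b(X),\qquad\gamma\in\operatorname{Br}(M).$$
In particular $M$ has no odd cohomology, so it is a K3 surface.

The equivalence $\Psi$ induces an isometry of integral Mukai lattices [HS]. So $mv_0$, the image of the point class, is primitive, and $m=1$. The twisted complex $\Psi^{-1}(\mathcal O_X)$ now has rank $\chi(\mathcal O_X,v_0)=1$. Its determinant is a $\gamma$-twisted line bundle, so $\gamma=0$.

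Since $\Psi^H$ preserves the point class, $(\Psi^H)^{-1}(1,0,0)=e^\ell$ for some $\ell\in\operatorname{NS}(M)$. After composing with the corresponding line bundle twist, $\Psi^H$ is graded and is the identity on $H^0$ and $H^4$.

The stability condition $\Psi^{-1}\tau$ then has central charge $e^{\theta'+i\omega'}$ with $\Psi^H\omega'=\omega$. It lies over $\mathcal P_0$, and all skyscraper sheaves are stable of phase $1$ for it. By [Br2, §§10–11], such a stability condition lies in $\operatorname{Stab}^\dagger(M)$, and $\omega'$ is ample.

The global Torelli theorem now gives an isomorphism $j:M\to X$ with $j_*=\Psi^H$. Thus $\Psi\circ j^*$ belongs to $\operatorname{Aut}^0$ and maps $\operatorname{Stab}^\dagger(X)$ to $\Sigma$.

So $\operatorname{Aut}^0$ acts transitively on the components. By [Br2, Theorem 1.1], the stabilizer of $\operatorname{Stab}^\dagger(X)$ acts simply transitively on the fibres of that component. Hence $\operatorname{Aut}^0$ acts simply transitively on the fibres of $\pi$. This proves Theorem B. ∎
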